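# Scattering poles and noncongruence subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** The scattering poles of a congruence subgroup of $\mathrm{SL}_2(\mathbb Z)$ come from the zeros of Dirichlet $L$-functions, and cluster around the line $\operatorname{Re}s=1/4$. We prove that this picture fails for every finite index subgroup having more cusps than its congruence closure. Almost all of its *new* poles lie a fixed distance to the right of that line. Each new cusp contributes at least $3/2$ times as many poles as a cusp of a congruence subgroup, and infinitely many poles have real part greater than $1/3-\varepsilon$. The results are unconditional, and extend to all finite-dimensional unitary representations of the modular group.

**Contents**

1. Introduction
2. The scattering determinant $\varphi_\rho$
3. Noncongruence representations cancel in residue classes
4. Twisted Ramanujan sums at low frequencies
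5. The new poles lie to the right of Selberg's line
6. Maass cusp forms and examples

## 1. Introduction

The continuous spectrum of a hyperbolic surface $\Gamma\backslash\mathbb H$ of finite area is described by its Eisenstein series. Their constant terms form a matrix whose size is the number $n_\Gamma$ of cusps. Its determinant $\varphi_\Gamma(s)$ is the *scattering determinant*, and the poles of $\varphi_\Gamma$ in $\operatorname{Re}s<1/2$ are the *scattering poles*. Selberg [Sel90] proved two facts about them that hold for every $\Gamma$ (see also [Kel]). First,
$$\sum_{|\operatorname{Im}s|\le T}\Big(\frac12-\operatorname{Re}s\Big)=\frac{n_\Gamma}{2\pi}T\log T+O(T),$$
where $s$ runs over the scattering poles. Second, for each $\sigma<1/4$, only $O(T)$ of these poles have $\operatorname{Re}s<\sigma$.

For a congruence subgroup, the number $1/4$ cannot be improved. In that case $\varphi_\Gamma$ is built from Dirichlet $L$-functions [Hux84]. There are $(2n_\Gamma/\pi+o(1))T\log T$ poles up to height $T$, and the Riemann hypothesis for these $L$-functions puts almost all of them on $\operatorname{Re}s=1/4$. No such formula is available for a general subgroup of $\mathrm{SL}_2(\mathbb Z)$, which leaves the following problem.

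$$\text{Which subgroups of }\mathrm{SL}_2(\mathbb Z)\text{ have their poles clustered around }\operatorname{Re}s=\tfrac14\,?$$

#### The new poles of a noncongruence subgroup

Let $\Gamma\le\mathrm{SL}_2(\mathbb Z)$ have finite index, and let $\overline\Gamma$ be the smallest congruence subgroup containing it. We call the poles of $\varphi_\Gamma/\varphi_{\overline\Gamma}$ in $\operatorname{Re}s<1/2$ the *new poles*. If $n_\Gamma=n_{\overline\Gamma}$, there are none; this is the generalized cycloidal case studied by Venkov [Ven87]. We show that this is the only case in which the poles cluster around Selberg's line.

**Theorem 1.** *Suppose that $n_\Gamma>n_{\overline\Gamma}$. There is $\eta=\eta(\Gamma)>0$ such that only $o(T\log T)$ new poles satisfy $|\operatorname{Im}s|\le T$ and $\operatorname{Re}s\le 1/4+\eta$.*

**Theorem 2.** *Suppose that $n_\Gamma>n_{\overline\Gamma}$. The number of new poles with $|\operatorname{Im}s|\le T$ is at least*
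$$\Big(\frac{3}{\pi}-o(1)\Big)(n_\Gamma-n_{\overline\Gamma})\,T\log T.$$
*For every $\varepsilon>0$, the number of them with $\operatorname{Re}s>1/3-\varepsilon$ is $\gg T\log T$.*

Both statements are contained in Theorem 5.1, which treats any unitary representation without a congruence constituent.

An excess of poles is predicted by the deformation theory of Phillips and Sarnak [PS85], in which cusp forms dissolve into scattering poles. Wolpert [Wol94] and Luo [Luo01] carried that theory much further, assuming bounds on eigenvalue multiplicities. Their conclusions concern generic members of a family, and so do not apply to a prescribed subgroup. For noncongruence subgroups, see the study of Fermat curves in [PS91] and the theoretical and numerical work of Strömberg [Str19].

The entries of the scattering matrix are Dirichlet series whose coefficients $a(c)$ are Ramanujan sums twisted by a representation. We pass from mean values of these series to their zeros as Selberg does in [Sel90]. The new input is Theorem 4.1, which saves a power in the mean square of $\sum_{c\asymp X}a(c)e(c\alpha)$ at all frequencies down to $X^{-1/3+\varepsilon}$. Its proof factors a matrix into two pieces to obtain a bilinear form, an idea due to Bourgain and Kontorovich [BK10]. The noncongruence hypothesis is used only near rational frequencies.

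#### Counting Maass cusp forms

Extra poles come at the expense of the discrete spectrum. Let $\mathcal N_\Gamma(T)$ be the number of eigenvalues of the Laplacian on $\Gamma\backslash\mathbb H$ that are at most $1/4+T^2$.

**Corollary 1.** *For every $\Gamma$ of finite index,*
$$\mathcal N_\Gamma(T)\le\frac{\operatorname{Area}(\Gamma\backslash\mathbb H)}{4\pi}T^2-\frac1\pi\Big(2n_\Gamma+\frac{n_\Gamma-n_{\overline\Gamma}}2\Big)T\log T+o(T\log T).$$
*Equality holds if $n_\Gamma=n_{\overline\Gamma}$.*

We deduce this in §6. We do not prove that the leading term of Weyl's law fails, which would require the number of poles to reach the order $T^2$.

The following heuristic, which plays no role in the proofs, indicates why that order is plausible. Unitarity forces the series $\sum a(c)c^{-1-2it}$ to have squared size about $t$. The terms with $c\le X$ should account for $\sum_{c\le X}|a(c)|^2/c^2$ of this. The density of poles at height $t$ should be proportional to $\log X$, for the first $X$ at which this sum reaches $t$. For $\mathrm{SL}_2(\mathbb Z)$, $a(c)$ is Euler's function, and $X\approx t$. If $a(c)$ has square-root cancellation, then $\log X\approx t$. Theorem 2 corresponds to the bound $X\ge t^{3/2-\varepsilon}$.

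### 1.1. Notations

We write $\Gamma(1)=\mathrm{SL}_2(\mathbb Z)$, $\Gamma(q)$ for its principal congruence subgroups, and $U=\{\pm\left(\begin{smallmatrix}1&*\\0&1\end{smallmatrix}\right)\}\subset\Gamma(1)$. The subgroup $\Gamma$ is always assumed to contain $-1$, which does not affect $\Gamma\backslash\mathbb H$.

Throughout, $\rho$ is a unitary representation of $\Gamma(1)$ on a finite-dimensional space $V$, with $\rho(-1)=1$. Its image may be infinite. We put $k=k_\rho=\dim V^U$. A representation is *congruence* if it is trivial on some $\Gamma(q)$. We call $\rho$ *purely noncongruence* if $V^{\Gamma(q)}=0$ for all $q$.

We put $e(x)=e^{2\pi ix}$ and write $\mathbf\Gamma$ for the gamma function. Zeros, poles and eigenvalues are counted with multiplicity. Implied constants may depend on $\rho$, on fixed test functions, and on parameters declared to be fixed.

## 2. The scattering determinant $\varphi_\rho$

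**Definition 2.1.** Let $P$ be the orthogonal projection onto $V^U$. For coprime $c,d$, let $\gamma_{c,d}\in\Gamma(1)$ have bottom row $(c,d)$. For $\operatorname{Re}s>1$, define endomorphisms of $V^U$ by
$$S(c)=\sum_{\substack{d\bmod c\\(c,d)=1}}P\rho(\gamma_{c,d})P,\qquad \Phi_\rho(s)=\sqrt\pi\,\frac{\mathbf\Gamma(s-\frac12)}{\mathbf\Gamma(s)}\sum_{c\ge1}\frac{S(c)}{c^{2s}}.$$
Put $\varphi_\rho=\det\Phi_\rho$, with $\varphi_\rho=1$ if $k=0$.

This is the scattering matrix of the Eisenstein series attached to $\rho$. We use the following classical facts [Hej83, Ven81].

**Theorem 2.2** (Selberg). *The function $\Phi_\rho$ is meromorphic on $\mathbb C$, satisfies $\Phi_\rho(s)\Phi_\rho(1-s)=1$, and is unitary on $\operatorname{Re}s=1/2$. In $\operatorname{Re}s\ge1/2$ it has finitely many poles, all in $(1/2,1]$. It is bounded on $\operatorname{Re}s\ge1/2$, $|\operatorname{Im}s|\ge1$.*

Let $\rho_\Gamma$ be the permutation representation on $\Gamma(1)/\Gamma$. The $U$-orbits correspond to the cusps $\mathfrak a$ of $\Gamma$, and their sizes are the widths $w_{\mathfrak a}$. Thus $k_{\rho_\Gamma}=n_\Gamma$. In the basis of normalized indicator functions of the orbits, the $(\mathfrak a,\mathfrak b)$ entry of $\Phi_{\rho_\Gamma}$ is $(w_{\mathfrak a}w_{\mathfrak b})^{s-1/2}$ times that of the usual scattering matrix of $\Gamma$. Hence, as in [VZ82],
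$$\varphi_{\rho_\Gamma}(s)=\Big(\prod_{\mathfrak a}w_{\mathfrak a}\Big)^{2s-1}\varphi_\Gamma(s).\tag{2.1}$$

**Lemma 2.3.** *We have $\rho_\Gamma=\rho_{\overline\Gamma}\oplus\rho^{\mathrm{new}}$, where $\rho^{\mathrm{new}}$ is purely noncongruence and $k_{\rho^{\mathrm{new}}}=n_\Gamma-n_{\overline\Gamma}$. The new poles of $\Gamma$ are the poles of $\varphi_{\rho^{\mathrm{new}}}$ in $\operatorname{Re}s<1/2$.*

*Proof.* Let $\rho^{\mathrm{new}}$ be the orthogonal complement of the functions on $\Gamma(1)/\overline\Gamma$. A function on $\Gamma(1)/\Gamma$ fixed by the normal subgroup $\Gamma(q)$ is right invariant under $\Gamma(q)\Gamma\supseteq\overline\Gamma$. So $\rho^{\mathrm{new}}$ contains no such function other than $0$. The rest follows from (2.1), since $\Phi_\rho$ respects direct sums. ∎

Write the zeros of $\varphi_\rho$ in $\operatorname{Re}s>1/2$ as $\frac12+b_j+i\gamma_j$. By the functional equation, the scattering poles are the points $\frac12-b_j-i\gamma_j$. For $\delta>0$, put
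$$R_\rho(T)=\sum_{|\gamma_j|\le T}1,\qquad L_\delta(T)=\sum_{|\gamma_j|\le T}\min(\delta,b_j),$$
$$M_\rho(T)=-\frac1{4\pi}\int_{-T}^T\frac{\varphi_\rho'}{\varphi_\rho}\Big(\frac12+it\Big)dt,\qquad J_\delta(T)=-\frac1{2\pi}\int_{-T}^T\log\Big|\varphi_\rho\Big(\frac12+\delta+it\Big)\Big|\,dt.$$

**Lemma 2.4.** *Fix $\delta>0$ and $0<\varepsilon<1$. Then*

1. $L_\delta((1-\varepsilon)T)-O(T)\le J_\delta(T)\le L_\delta((1+\varepsilon)T)+O(T)$;
2. $\sum_{|\gamma_j|\le T}b_j=\big(\frac k{2\pi}+o(1)\big)T\log T$;
3. $M_\rho(T)\ge\frac12R_\rho((1-\varepsilon)T)-O(T)$.

*Proof.* Apart from its gamma factors, $\varphi_\rho$ is a nonzero ordinary Dirichlet series. Far to the right, its first nonzero term dominates. So the $b_j$ are bounded, and for a sufficiently large fixed $\delta_1>\sup b_j$,
$$|\varphi_\rho(\tfrac12+\delta_1+it)|\asymp(1+|t|)^{-k/2}.\tag{2.2}$$

Multiply $\varphi_\rho$ by $(s-s_0)/(s+s_0-1)$ for each pole $s_0\in(1/2,1]$. By Theorem 2.2, the result is an inner function on $\operatorname{Re}s>1/2$ that is analytic across the boundary. It is therefore a Blaschke product times an exponential. In particular,
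$$\sum_j\frac{b_j}{1+\gamma_j^2}<\infty,\qquad\text{and so}\qquad\sum_{|\gamma_j|\le T}b_j\ll T^2.\tag{2.3}$$
The exponential and the finitely many extra factors contribute $O(T)$ to $J_\delta$ and $M_\rho$.

The $j$-th Blaschke factor contributes to $-\log|\varphi_\rho(\frac12+\delta+it)|$ the nonnegative function
$$\frac12\log\frac{(\delta+b_j)^2+(t-\gamma_j)^2}{(\delta-b_j)^2+(t-\gamma_j)^2}\le\frac{2\delta b_j}{(t-\gamma_j)^2},$$
whose integral over $\mathbb R$ is $2\pi\min(\delta,b_j)$. If $|\gamma_j|>(1+\varepsilon)T$, its integral over $[-T,T]$ is $O(Tb_j/\gamma_j^2)$. If $|\gamma_j|\le(1-\varepsilon)T$, its integral outside $[-T,T]$ is $O(b_j/T)$. By (2.3), both errors sum to $O(T)$, which proves (1).

Part (2) follows from (1) with $\delta=\delta_1$ and from (2.2), on letting $\varepsilon\to0$. For (3), the $j$-th factor contributes $2b_j/(b_j^2+(t-\gamma_j)^2)$ to $-\varphi_\rho'/\varphi_\rho$. This is positive, has integral $2\pi$, and obeys the same tail bound. ∎

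For the rest of the paper, fix unit vectors $u,u'\in V^U$ and put
$$a(c)=\langle S(c)u,u'\rangle,\qquad\text{so that}\quad|a(c)|\le c.$$

**Definition 2.5.** For a primitive column vector $x\in\mathbb Z^2$, put $A(x)=\rho(\gamma)u$, where $\gamma\in\Gamma(1)$ has first column $x$. For a primitive row vector $v$, put $B(v)=\rho(\gamma)^{-1}u'$, where $\gamma$ has bottom row $v$. Both functions are $0$ on imprimitive vectors.

These are well defined because $u$ and $u'$ are fixed by $U$. They have norm at most $1$, and $A(\gamma x)=\rho(\gamma)A(x)$.

## 3. Noncongruence representations cancel in residue classes

In this section and the next, $\rho$ is purely noncongruence. Our aim here is to show that $A$ cancels in most residue classes modulo $r$, as soon as the range of summation is a little longer than $r$.

**Proposition 3.1.** *There is $\kappa=\kappa(\rho)\in(0,1]$ with the following property. Let $1\le r\le N$ be integers, let $\theta\in\mathbb R^2$, and let $\mathcal C$ be a convex subset of $\{N/2\le|x|\le2N\}$. Then*
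$$\Bigg(\sum_{z\in(\mathbb Z/r)^2}\Big\|\sum_{\substack{x\in\mathcal C\\x\equiv z\ (r)}}A(x)e(\theta\cdot x)\Big\|^2\Bigg)^{1/2}\ll(1+N|\theta|)\frac{N^2}{r}\Big(\frac Nr\Big)^{-\kappa}.$$

We need a spectral gap that is uniform over congruence twists. For representations with finite image, results of this kind are due to Sarnak–Xue [SX91] and Kelmer–Silberman [KS]. We give a direct proof, using the familiar device of passing from a representation to its endomorphisms.

**Lemma 3.2.** *There is $\lambda=\lambda(\rho)>0$ such that, for every unitary congruence representation $(\sigma,W)$, the Laplacian on $\rho\otimes\sigma$-equivariant $L^2$ functions $\mathbb H\to V\otimes W$ is at least $\lambda$.*

*Proof.* We may assume that $\sigma$ is irreducible. The hypothesis on $\rho$ implies that $\rho\otimes\sigma$ has no invariant vector, so $0$ is not an eigenvalue. The spectrum below $1/4$ is discrete, so each individual $\sigma$ has a gap. Let $d=\dim V$. Only finitely many irreducible congruence representations have dimension less than $2d$ [NW76]. Hence we may assume that $\dim W\ge2d$.

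Let $f$ be smooth, equivariant, and compactly supported modulo $\Gamma(1)$. View its values as maps $V^*\to W$, with the Hilbert–Schmidt norm. Put $F=ff^*/|f|$, with $F=0$ where $f=0$. This is an equivariant Lipschitz function with values in $\operatorname{End}W$. Since $f$ has rank at most $d$,
$$|F|^2\ge|f|^2/d,\qquad\operatorname{tr}F=|f|,\qquad|\nabla F|\le3|\nabla f|.$$
Its trace-free part $F_0$ therefore satisfies
$$|F_0|^2\ge\Big(\frac1d-\frac1{\dim W}\Big)|f|^2\ge\frac{|f|^2}{2d}.$$
By Schur's lemma, $F_0$ has mean zero on $\Gamma(q)\backslash\mathbb H$, where $q$ is the level of $\sigma$. Selberg's theorem [Sel65] gives $\int|\nabla F_0|^2\ge\frac3{16}\int|F_0|^2$. Thus $\int|\nabla f|^2\ge\frac1{96d}\int|f|^2$. ∎

A spectral gap gives decay of matrix coefficients in the following standard form [Rat87, CHH88].

**Theorem 3.3.** *Let $\Pi$ be a unitary representation of $\mathrm{SL}_2(\mathbb R)$ on whose $\mathrm{SO}(2)$-fixed vectors the Laplacian is at least $\lambda>0$. There is $\kappa_0=\kappa_0(\lambda)\in(0,1]$ such that*
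$$|\langle\Pi(h)F_1,F_2\rangle|\ll_\lambda\|h\|^{-\kappa_0}\mathcal S(F_1)\mathcal S(F_2).$$
*Here $\mathcal S(F)=\|F\|+\|\partial F\|$, and $\partial$ is the derivative along $\mathrm{SO}(2)$.*

*Proof of Proposition 3.1.* Let $\pi$ be the tensor product of $\rho$ with the permutation representation on $(\mathbb Z/r)^2$. Put $A_r(x)=A(x)\otimes\mathbf 1_{x\bmod r}$, so that $A_r(\gamma x)=\pi(\gamma)A_r(x)$. With $g(x)=\mathbf 1_{\mathcal C}(x)e(\theta\cdot x)$, we must bound $\|\sum_xA_r(x)g(x)\|$.

A residue class has $O(N^2/r^2)$ points with $|x|\ll N$. So, if $|g_1|\le1$ and $g_1$ is supported on $n$ such points,
$$\Big\|\sum_xA_r(x)g_1(x)\Big\|\ll n^{1/2}N/r.\tag{3.1}$$
We may therefore assume that $M=N/r$ is large. Let $\Delta\ge1/M$ be a small parameter.

*Step 1: approximating $g$.* Choose a smooth $f\ge0$ on $\mathbb R^2$ of integral $1$, supported within $\Delta r$ of $(r,0)$, with $f\ll(\Delta r)^{-2}$ and $|\nabla f|\ll(\Delta r)^{-3}$. Choose a smooth probability density $\psi$ on $\mathrm{SL}_2(\mathbb R)$, supported within $\Delta$ of the identity, with $C^1$ norm $O(\Delta^{-4})$. Let $h_{\vartheta,\tau}$ be $\operatorname{diag}(\tau,\tau^{-1})$ followed by the rotation through $\vartheta$, and let $e_\vartheta=(\cos\vartheta,\sin\vartheta)$. Define
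$$\tilde g(x)=\iiint g(\tau re_\vartheta)\,f(h_{\vartheta,\tau}^{-1}h^{-1}x)\,\psi(h)\,r^2\tau\,d\tau\,d\vartheta\,dh.$$

On the support of the integrand, $\tau\asymp M$ and $|x-\tau re_\vartheta|\ll\Delta N$. If $h^{-1}x=\varrho e_\phi$, then
$$h_{\vartheta,\tau}^{-1}h^{-1}x=\big(\varrho\tau^{-1}\cos(\phi-\vartheta),\ \varrho\tau\sin(\phi-\vartheta)\big).$$
For $x\in\mathcal C$, this expression parametrizes the support of $f$ by pairs $(\tau,\vartheta)$ near $(\varrho/r,\phi)$. Its Jacobian is $\varrho^2\tau^{-1}\cos2(\phi-\vartheta)=r^2\tau(1+O(\Delta))$.

It follows that $\tilde g-g\ll\Delta(1+N|\theta|)$, except within $O(\Delta N)$ of the boundary of $\mathcal C$. That layer has $O(\Delta N^2)$ lattice points, and $\tilde g-g\ll1$ there. By (3.1),
$$\Big\|\sum_xA_r(x)(g-\tilde g)(x)\Big\|\ll\Delta^{1/2}(1+N|\theta|)N^2/r.\tag{3.2}$$

*Step 2: mixing.* Put $\Theta(h)=\sum_xA_r(x)f(h^{-1}x)$. Then $\Theta(\gamma h)=\pi(\gamma)\Theta(h)$. Suppose that $h\cdot i=\xi+iy$ lies in the standard fundamental domain. The vectors $x$ that contribute satisfy
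$$|x_2|\le2r/\sqrt y,\qquad|x_1-\xi x_2|\le2r\sqrt y.$$
There are $O(r^2)$ such primitive vectors, and $O(\sqrt y)$ in each residue class. Thus $\|\Theta(h)\|^2\ll(\Delta r)^{-4}r^2\sqrt y$, which is integrable for $d\xi\,dy/y^2$. The same argument applies to $\partial\Theta$. So $\Theta$ lies in the representation $\Pi$ of $\mathrm{SL}_2(\mathbb R)$ induced from $\pi$, and $\mathcal S(\Theta)\ll\Delta^{-3}/r$.

For a unit vector $\zeta$ in the space of $\pi$, put $\Psi(h)=\sum_\gamma\psi(\gamma^{-1}h)\pi(\gamma)\zeta$. Then $\mathcal S(\Psi)\ll\Delta^{-4}$. By unfolding, Lemma 3.2 and Theorem 3.3,
$$\Big\langle\sum_xA_r(x)\tilde g(x),\zeta\Big\rangle=\iint g(\tau re_\vartheta)\langle\Pi(h_{\vartheta,\tau})\Theta,\Psi\rangle\,r^2\tau\,d\tau\,d\vartheta\ll M^{-\kappa_0}\Delta^{-7}\frac{N^2}r.$$
Combine this with (3.2), and take $\Delta=M^{-\kappa_0/8}$ and $\kappa=\kappa_0/16$. ∎

## 4. Twisted Ramanujan sums at low frequencies

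The main estimate of the paper is the following.

**Theorem 4.1.** *Fix $0<\varepsilon<1/3$. There is $\eta=\eta(\rho,\varepsilon)>0$ such that, for any fixed $\omega\in C_c^\infty(0,\infty)$ and all $1\le w\le X^{1/3-\varepsilon}$,*
$$\int_{1/w\le|\alpha|\le2/w}\Big|\sum_ca(c)\,\omega(c/X)\,e(c\alpha)\Big|^2d\alpha\ll\frac{X^{3-\eta}}{w^2}.$$

We may assume that $X$ is large. By complex conjugation, it suffices to treat $\alpha>0$. Put
$$N=\lfloor wX^\varepsilon\rfloor,\qquad H=X^{\kappa\varepsilon/17},\qquad I=[1/(2w),\,3/w].$$
The hypothesis on $w$ gives
$$N^2w\le X^{1-\varepsilon}.\tag{4.1}$$
Let $\mathcal F$ be the set of primitive vectors $x$ with $1\le x_1,x_2\le N<x_1+x_2$.

**Lemma 4.2.** *For $c>N$,*
$$a(c)=\sum_{x\in\mathcal F}\ \sum_{\substack{v\in\mathbb Z_{>0}^2\\v\cdot x=c}}\langle A(x),B(v)\rangle.$$

*Proof.* Pairs of consecutive Farey fractions $p_1/x_1<p_2/x_2$ of order $N$ in $[0,1]$ correspond bijectively to the vectors $x\in\mathcal F$. For such a pair, $\gamma=\left(\begin{smallmatrix}x_1&p_1\\x_2&p_2\end{smallmatrix}\right)$ lies in $\Gamma(1)$. A reduced fraction $d/c\in(0,1)$ with $c>N$ lies strictly between the members of exactly one pair. It lies between them precisely when $(c,d)=v\gamma$ with $v\in\mathbb Z_{>0}^2$ primitive. In that case $\langle\rho(\gamma_{c,d})u,u'\rangle=\langle A(x),B(v)\rangle$. ∎

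Split $\mathcal F$ according to which coordinate is smaller. The two halves are treated identically, with the coordinates interchanged, so consider the half $x_1\le x_2$. Divide it into the sets $\mathcal F_Q$ on which $Q/2<x_1\le Q$, where $Q=N/2^j\ge1$. On $\mathcal F_Q$ we have $x_2>N/2$, and $x_2$ takes at most $Q$ values. In particular, $\#\mathcal F_Q\le Q^2$.

Put $V_1=X/Q$ and $V_2=X/N$. If $x\in\mathcal F_Q$ and $\omega(v\cdot x/X)\ne0$, then $v$ lies in the box $\mathcal B=[1,CV_1]\times[1,CV_2]$, where $C$ depends only on $\omega$. Define
$$F_Q(\alpha)=\sum_{v\in\mathcal B}\sum_{x\in\mathcal F_Q}\langle A(x),B(v)\rangle\,e(\alpha\,v\cdot x),$$
and, for $\alpha\in I$,
$$\nu(\alpha)=\#\{(D,E)\in\mathbb Z^2:\ 0<|D|\le QN,\ |\alpha D-E|\le2QN/X\}.$$
By (4.1), each pair counted here has $E\ne0$, and $E$ determines $D$. Since $|E|\ll QN/w$, we have
$$\nu(\alpha)\ll QN/w.\tag{4.2}$$

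**Lemma 4.3.** *For every measurable $\mathfrak m\subset I$,*
$$\int_{\mathfrak m}|F_Q|^2\ll\frac{X^3}{N^2}\Big(1+H^{1/4}\Big(\frac1w+\frac1Q\Big)\sup_{\mathfrak m}\nu\Big).$$

*Proof.* Let $\mu\in L^2(\mathfrak m)$ have norm $1$. Choose a Schwartz function $\psi\ge0$ with $\psi\ge1$ on $[0,C]$ and $\hat\psi$ supported in $[-1,1]$. By Cauchy–Schwarz,
$$\Big|\int\mu F_Q\Big|^2\ll V_1V_2\sum_{v\in\mathbb Z^2}\psi\Big(\frac{v_1}{V_1}\Big)\psi\Big(\frac{v_2}{V_2}\Big)\Big\|\sum_{x\in\mathcal F_Q}A(x)\int\mu(\alpha)e(\alpha\,v\cdot x)\,d\alpha\Big\|^2.$$
Expand the square, with variables $(x,\alpha)$ and $(y,\alpha')$, and apply Poisson summation in $v$. The term indexed by $n\in\mathbb Z^2$ is $O(V_1V_2)$, and vanishes unless
$$|\alpha x_1-\alpha'y_1-n_1|\le Q/X,\qquad|\alpha x_2-\alpha'y_2-n_2|\le N/X.\tag{4.3}$$
Given the other variables, (4.3) confines $\alpha'$ to an interval of length at most $4/X$. Using $2|\mu(\alpha)\mu(\alpha')|\le|\mu(\alpha)|^2+|\mu(\alpha')|^2$ and symmetry, and then taking the supremum over $\mu$, we obtain
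$$\int_{\mathfrak m}|F_Q|^2\ll\frac{X^3}{Q^2N^2}\sup_{\alpha\in\mathfrak m}K(\alpha).$$
Here $K(\alpha)$ counts the triples $(x,y,n)\in\mathcal F_Q^2\times\mathbb Z^2$ satisfying (4.3) for some $\alpha'\in I$.

For such a triple, $n_1\ll Q/w$ and $n_2\ll N/w$. Put
$$D=x_1y_2-x_2y_1,\qquad E=n_1y_2-n_2y_1.$$
Then $|D|\le QN$, and eliminating $\alpha'$ from (4.3) gives $|\alpha D-E|\le2QN/X<1$.

- *(Case 1)* Suppose that $D=0$. Then $x=y$ and $E=0$, so $n$ is one of $O(1)$ integer multiples of $y$. This gives $O(Q^2)$ triples.

- *(Case 2)* Suppose that $D\ne0$. Fix one of the $\nu(\alpha)$ possible pairs $(D,E)$, and recall that $E\ne0$. There are $O((Q/w+1)Q)$ choices of $(n_1,y_2)$. If $n_1y_2\ne E$, the divisor bound leaves $O(H^{1/4})$ choices of $(n_2,y_1)$. The equality $n_1y_2=E$ holds for $O(H^{1/4})$ pairs $(n_1,y_2)$; it forces $n_2=0$ and leaves at most $Q$ choices of $y_1$. Finally, $y$ and $D$ determine $x$ modulo $\mathbb Zy$, which leaves $O(1)$ choices of $x$.

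Thus $K(\alpha)\ll Q^2+H^{1/4}(Q^2/w+Q)\nu(\alpha)$. ∎

Let $\mathfrak M$ be the union of the intervals $|\alpha-m/r|\le6H/X$ over the coprime pairs $(m,r)$ with $1\le m\le4H$ and $w/6\le r\le wH$.

**Lemma 4.4.** *For $\alpha\in I\setminus\mathfrak M$, we have $\nu(\alpha)\ll N^2/(wH)$.*

*Proof.* Consider the parallelogram $|D|\le QN$, $|\alpha D-E|\le2QN/X$. If its lattice points are not collinear, then Pick's theorem bounds their number by a constant times its area. By (4.1), this is $O(N^4/X)=O(N^2X^{-\varepsilon}/w)$.

Otherwise, if $\nu(\alpha)>0$, its lattice points are multiples of one primitive point $(r,m)$ of the parallelogram, with $r\ge1$. Hence
$$\nu(\alpha)\ll\frac{N^2}{\max(r,\,X|\alpha r-m|)}.$$
This suffices unless $r\le wH$ and $|\alpha r-m|\le wH/X$. In that case $m\ne0$ and $|\alpha r-m|\le1/2$, so $1\le m\le4H$ and $r\ge w/6$. Then $\alpha\in\mathfrak M$. ∎

**Lemma 4.5.** *If $Q>N/H$, then $\int_{\mathfrak M}|F_Q|^2\ll X^3/(w^2H)$.*

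*Proof.* Fix $m\le4H$ and $|\beta|\le6H/X$. Sums over $r$ will run over $w/6\le r\le wH$ with $(r,m)=1$.

We first separate the variables in $e(\beta\,v\cdot x)$. For $v\in\mathcal B$ we have $|\beta Nv|\ll H^2$. Fix a smooth $\chi$ supported in $(-1,2)^2$ and equal to $1$ on $[0,1]^2$. Expand $\chi(\xi)e(\beta Nv\cdot\xi)$ in a Fourier series of period $3$. For $x\in\mathcal F_Q$, this gives
$$e(\beta\,v\cdot x)=\sum_{j\in\mathbb Z^2}c_j(v)\,e\Big(\frac{j\cdot x}{3N}\Big),\qquad C_j:=\sup_{v\in\mathcal B}|c_j(v)|\ll\Big(1+\frac{|j|}{H^2}\Big)^{-5}.$$
Therefore
$$F_Q\Big(\frac mr+\beta\Big)=\sum_j\sum_z\big\langle Y_{j,r}(z),\,\hat B_j(mz/r)\big\rangle,$$
where $z$ runs over the elements of order $r$ in $(\mathbb Z/r)^2$, and
$$Y_{j,r}(z)=\sum_{\substack{x\in\mathcal F_Q\\x\equiv z\ (r)}}A(x)\,e\Big(\frac{j\cdot x}{3N}\Big),\qquad\hat B_j(\xi)=\sum_{v\in\mathcal B}\overline{c_j(v)}\,B(v)\,e(-v\cdot\xi).$$

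The set $\mathcal F_Q$ consists of the primitive points of a convex region, and $N/r\gg X^{\varepsilon/2}$. So Proposition 3.1 gives
$$\sum_z\|Y_{j,r}(z)\|^2\ll(1+|j|)^2N^4w^{-2}X^{-\kappa\varepsilon}.$$

As $r$ and $z$ vary, the points $mz/r\in\mathbb R^2/\mathbb Z^2$ are distinct, and hence $(wH)^{-2}$-separated. By (4.1), $(wH)^2\le V_2\le V_1$. The two-dimensional large sieve inequality [Hux68] gives
$$\sum_{r,z}\|\hat B_j(mz/r)\|^2\ll\prod_{i=1}^2\big(V_i+(wH)^2\big)\sum_{v\in\mathcal B}|c_j(v)|^2\ll C_j^2\,\frac{H^2X^4}{N^4}.$$

Apply Cauchy–Schwarz in $z$ and Minkowski's inequality in $j$. Since $\sum_jC_j(1+|j|)\ll H^6$, we get
$$\sum_r\Big|F_Q\Big(\frac mr+\beta\Big)\Big|^2\ll\frac{H^{14}X^{4-\kappa\varepsilon}}{w^2}.$$
Summing over $m$ and integrating over $\beta$ costs a factor $O(H^2/X)$. As $X^{\kappa\varepsilon}=H^{17}$, the lemma follows. ∎

*Proof of Theorem 4.1.* We claim that, for every $Q$,
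$$\int_I|F_Q|^2\ll X^3w^{-2}H^{-3/4}.\tag{4.4}$$
If $Q\le N/H$, then Lemma 4.3 and (4.2) bound the integral by a constant times
$$\frac{X^3}{w^2}\Big(\frac{w^2}{N^2}+H^{1/4}\Big(\frac QN+\frac wN\Big)\Big),$$
which is enough. If $Q>N/H$, then $Q\ge w$. In this case, use Lemmas 4.3 and 4.4 on $I\setminus\mathfrak M$, and Lemma 4.5 on $\mathfrak M$.

By Lemma 4.2 and Fourier inversion, the sum in the theorem is a sum of $O(\log X)$ terms of the form
$$\int\hat\omega(\tau)\,F_Q(\alpha+\tau/X)\,d\tau.$$
The range $|\tau|>X^{1/2}$ is negligible. In the remaining range, $\alpha+\tau/X\in I$. So (4.4) and Minkowski's inequality prove the theorem with $X^\eta=H^{1/2}$. ∎

## 5. The new poles lie to the right of Selberg's line

By Lemma 2.3, the next theorem contains Theorems 1 and 2. Its first part is Selberg's bound, which we recover along the way.

**Theorem 5.1.** *For every $\rho$, we have $R_\rho(T)\ge(2k/\pi-o(1))T\log T$. If $\rho$ is purely noncongruence and $k\ge1$, then the following hold.*

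1. *For some $\eta>0$, only $o(T\log T)$ scattering poles have $|\operatorname{Im}s|\le T$ and $\operatorname{Re}s\le1/4+\eta$.*
2. *$R_\rho(T)\ge(3k/\pi-o(1))T\log T$.*
3. *For every $\varepsilon>0$, there are $\gg T\log T$ scattering poles with $|\operatorname{Im}s|\le T$ and $\operatorname{Re}s>1/3-\varepsilon$.*

We first convert Theorem 4.1 into a mean value estimate. For a fixed smooth $\omega$ supported in $[1/2,2]$, put
$$D_X(t)=\sum_ca(c)\,c^{-1-it}\,\omega(c/X),\qquad\mathcal I(X,T)=\int_{T\le|t|\le2T}|D_X(t)|^2dt.$$

**Lemma 5.2.** *Let $X\ge1/2$ and $T\ge2$. For every $\rho$, we have $\mathcal I(X,T)\ll TX$ if $X\le T$. If $\rho$ is purely noncongruence and $0<\varepsilon\le1/4$ is fixed, there is $\eta=\eta(\rho,\varepsilon)\in(0,1/5]$ such that*
$$\mathcal I(X,T)\ll T\min(X,T)\,X^{-\eta}\qquad\text{for }X\le T^{3/2-\varepsilon}.$$

*Proof.* For $X\le T$, the mean value theorem for Dirichlet polynomials gives
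$$\mathcal I(X,T)\ll TX^{-2}\sum_c|a(c)\omega(c/X)|^2.$$
The last sum is always $O(X^3)$. In the purely noncongruence case it is $O(X^{3-\eta})$, by Parseval's identity and Theorem 4.1 with $w=1$.

Now let $T<X\le T^{3/2-\varepsilon}$, so that $1<X/T\le X^{1/3-4\varepsilon/9}$. Choose $\omega_1\in C_c^\infty(0,\infty)$ equal to $1$ on $[1/2,2]$, and put $G(\alpha)=\sum_ca(c)\omega_1(c/X)e(c\alpha)$. By Fourier inversion,
$$D_X(t)=\int_{\mathbb R}G(\alpha)\int_0^\infty\omega(y/X)\,y^{-it}e(-\alpha y)\,\frac{dy}y\,d\alpha.$$
Let $\mathcal A=\{T/(32X)\le|\alpha|\le2T/X\}$. Outside $\mathcal A$, the inner phase has derivative $\gg T/X+|\alpha|$. Integration by parts then bounds the inner integral by $O_K((T+|\alpha|X)^{-K})$ for every $K$. Since $G\ll X^2$, this range is negligible.

What remains is the Mellin transform of $\omega(y/X)G_1(y)$, where $G_1(y)=\int_{\mathcal A}G(\alpha)e(-\alpha y)\,d\alpha$. By Plancherel's theorem, applied twice, its squared $L^2$ norm in $t$ is
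$$2\pi\int_0^\infty|\omega(y/X)G_1(y)|^2\frac{dy}y\ll\frac1X\int_{\mathcal A}|G|^2.$$
Theorem 4.1, with $\varepsilon/3$ in place of $\varepsilon$ and six values $w\asymp X/T$, bounds this by $O(T^2X^{-\eta})$. ∎

**Proposition 5.3.** *Fix $0<\delta\le1/4$. Then*
$$L_\delta(T)\ge\Big(\frac{k\beta}{2\pi}-o(1)\Big)T\log T$$
*holds for every $\rho$ with $\beta=4\delta$. If $\rho$ is purely noncongruence and $\varepsilon,\eta$ are as in Lemma 5.2, it holds with*
$$\beta=\min\big(1,\ 4\delta+\eta,\ (6-4\varepsilon)\delta\big).$$

*Proof.* Put $Z(z)=\sum_ca(c)c^{-1-z}$, so that
$$\langle\Phi_\rho(s)u,u'\rangle=\sqrt\pi\,\frac{\mathbf\Gamma(s-\frac12)}{\mathbf\Gamma(s)}\,Z(2s-1).$$
By Theorem 2.2 and Stirling's formula, $Z(z)\ll|\operatorname{Im}z|^{1/2}$ for $0\le\operatorname{Re}z\le3$ and $|\operatorname{Im}z|\ge2$. In this strip $Z$ has finitely many poles, all in $(0,1]$.

Let $W$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Its Mellin transform $\tilde W$ decays rapidly on vertical lines, and its only pole is simple, at $0$, with residue $1$. Let $z=2\delta+2it$ with $T\le|t|\le2T$, and let $1\le Y\le T^2$. In
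$$\sum_ca(c)c^{-1-z}W(c/Y)=\frac1{2\pi i}\int_{(2)}Z(z+\xi)\,\tilde W(\xi)\,Y^\xi\,d\xi,$$
move the contour to $\operatorname{Re}\xi=-2\delta$. The poles of $Z$ occur at $|\operatorname{Im}\xi|\asymp T$, so their residues are negligible. We obtain
$$Z(z)=\sum_ca(c)c^{-1-z}W(c/Y)+O(T^{1/2}Y^{-2\delta}).$$

Take $\omega(y)=(W(y)-W(2y))y^{-2\delta}$. The last sum equals $\sum_XX^{-2\delta}D_X(2t)$, over $X=Y/2^j\ge1/2$. Letting $u,u'$ run through an orthonormal basis of $V^U$, we find
$$\frac1T\int_{T\le|t|\le2T}\big\|\Phi_\rho(\tfrac12+\delta+it)\big\|^2dt\ll Y^{-4\delta}+\frac{(\log T)^2}{T^2}\max_{u,u',\,X\le Y}X^{-4\delta}\,\mathcal I(X,2T).$$
Choose $Y=T$ in general, and $Y=T^{3/2-\varepsilon}$ in the purely noncongruence case. By Lemma 5.2, the right side is $O(T^{-\beta}(\log T)^2)$ in both cases.

Since $|\varphi_\rho|\le\|\Phi_\rho\|^k$, concavity of the logarithm gives
$$-\int_{T\le|t|\le2T}\log\big|\varphi_\rho(\tfrac12+\delta+it)\big|\,dt\ge(k\beta-o(1))\,T\log T.$$
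Summing over dyadic intervals, we get $J_\delta(T)\ge(k\beta/2\pi-o(1))T\log T$. Now apply Lemma 2.4(1), and let the parameter $\varepsilon$ of that lemma tend to $0$. ∎

*Proof of Theorem 5.1.* Since $R_\rho(T)\ge L_\delta(T)/\delta$, the first assertion follows from Proposition 5.3 with $\beta=4\delta$. Suppose now that $\rho$ is purely noncongruence.

(1) Take $\varepsilon=1/4$, and let $\eta_1\le1/5$ be the resulting exponent in Lemma 5.2. For $\delta=(1-\eta_1)/4\ge1/5$, we have $\beta=1$. Subtracting Proposition 5.3 from Lemma 2.4(2) gives
$$\sum_{|\gamma_j|\le T}\max(b_j-\delta,0)=o(T\log T).$$
Hence only $o(T\log T)$ of these zeros have $b_j\ge1/4-\eta_1/8$.

(2) Take $\varepsilon$ arbitrarily small and $\delta=\eta/2$, with $\eta$ as in Lemma 5.2. Then $\beta=(6-4\varepsilon)\delta$, so
$$R_\rho(T)\ge\frac{L_\delta(T)}\delta\ge\Big(\frac{(3-2\varepsilon)k}\pi-o(1)\Big)T\log T.$$

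(3) By Lemma 2.4(2), the number of zeros with $|\gamma_j|\le T$ and $b_j\ge1/6+\varepsilon$ is at most
$$\Big(\frac{3k}{\pi(1+6\varepsilon)}+o(1)\Big)T\log T.$$
Subtract this from the bound in (2). ∎

## 6. Maass cusp forms and examples

Let $M_\Gamma$ be defined from $\varphi_\Gamma$ in the same way as $M_\rho$ from $\varphi_\rho$. The Weyl–Selberg formula ([Hej83], [Ven81]; see [Mül, §4]) states that
$$\mathcal N_\Gamma(T)+M_\Gamma(T)=\frac{\operatorname{Area}(\Gamma\backslash\mathbb H)}{4\pi}T^2-\frac{n_\Gamma}\pi T\log T+O(T).\tag{6.1}$$

*Proof of Corollary 1.* By Theorem 5.1 and Lemma 2.4(3), every $\rho$ satisfies
$$M_\rho(T)\ge(k_\rho/\pi-o(1))\,T\log T.\tag{6.2}$$
If $\rho$ is purely noncongruence, then $k_\rho$ may be replaced by $3k_\rho/2$. So (2.1) and Lemma 2.3 give
$$M_\Gamma(T)\ge\frac1\pi\Big(n_{\overline\Gamma}+\frac32(n_\Gamma-n_{\overline\Gamma})-o(1)\Big)T\log T.$$
With (6.1), this proves the inequality.

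For $\rho=\rho_{\pm\Gamma(q)}$, Huxley's formula for the scattering determinant [Hux84] shows that (6.2) is an asymptotic equality. Both $M_\rho$ and $k_\rho$ are additive, so equality holds for every direct summand, and in particular for $\rho_{\overline\Gamma}$. If $n_\Gamma=n_{\overline\Gamma}$, then $\varphi_{\rho^{\mathrm{new}}}=1$, and the last assertion follows. ∎

**Example 6.1** (Unramified covers). Let $\Gamma\subset\pm\Gamma(q)$ correspond to a connected unramified cover of the compact modular curve $X(q)$, of degree $d\ge2$. Then $\overline\Gamma$ contains every conjugate of $\left(\begin{smallmatrix}1&q\\0&1\end{smallmatrix}\right)$. By Wohlfahrt's theorem [Woh64], a congruence subgroup with this property contains $\Gamma(q)$. Hence $\overline\Gamma=\pm\Gamma(q)$ and $n_\Gamma=d\,n_{\overline\Gamma}$. Theorems 1 and 2 therefore apply to every such cover.

**Example 6.2** (Fermat curves). For a prime $p\ge5$, let $\Gamma$ be the kernel of the natural map $\Gamma(2)\to(\mathbb Z/p)^2$. It uniformizes the Fermat curve of degree $p$ with its $3p$ cusps removed. The closure of $\Gamma(2)$ in $\mathrm{SL}_2(\widehat{\mathbb Z})$ has no quotient of order $p$, so $\overline\Gamma=\Gamma(2)$. Thus there are at least $(9(p-1)/\pi-o(1))T\log T$ new poles up to height $T$.

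**Example 6.3** (Characters). Let $\chi$ be a unitary character of a congruence subgroup, trivial on $-1$ and on the stabilizer of at least one cusp. Suppose that $\chi$ is trivial on no $\Gamma(q)$. For $q$ sufficiently divisible, the representation induced from $\chi$ restricts to $\Gamma(q)$ as a sum of conjugates of $\chi$, none of them trivial. It is therefore purely noncongruence. So Theorem 5.1 holds at every noncongruence point of a family of such characters, including the points of finite order.
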